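\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[Monodromy data of isomonodromic deformations]{On the Monodromy Data of Solutions to the Isomonodromy Equations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution to the Jimbo--Miwa--Ueno equations is determined by its monodromy data. We determine which data occur, in every rank, when at least one pole is irregular: they are those in which every invariant subspace has non-positive sum of exponents. This follows from a formula for the cohomology of a generic isomonodromic deformation on any compact Riemann surface. The formula also gives semistability of the deformed bundle in degree zero, and it shows that Dubrovin's Riemann--Hilbert problem for semisimple Frobenius manifolds is generically solvable for all admissible data. For the Schlesinger equations we obtain a sharp bound on the generic splitting type.
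\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

The {\it Jimbo--Miwa--Ueno equations} \cite{JMU} govern the monodromy preserving deformations of a linear system
\begin{equation}\label{sys}
\frac{d\Phi}{dz}=A(z)\Phi .
\end{equation}
Here $A(z)$ is a rational $m\times m$ matrix, and at each multiple pole of $A(z)dz$ the leading coefficient has distinct eigenvalues. Such poles are called {\it irregular}. In a local coordinate $x$ at an irregular pole the system has a formal solution
$$
\hat\Psi(x)\,x^{\Lambda}\,{\rm diag}\,(e^{q_1},\dots,e^{q_m}),
$$
where $\Lambda$ is diagonal and the $q_i$ are polynomials in $1/x$ without constant term. It is the expansion of a canonical solution in each Stokes sector. At a simple pole there is a Levelt solution $\Psi(x)x^\Lambda x^R$, and we allow resonances. The eigenvalues of the matrices $\Lambda$ are the {\it exponents}. The independent variables, or {\it times}, are the positions of the poles and the coefficients of the $q_i$. If all poles are simple, one obtains the Schlesinger equations.

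The {\it monodromy data} $\cM$ consist of the matrices $\Lambda$ and $R$, the Stokes matrices and the connection matrices. Besides the usual conditions on their shape, they satisfy two relations: the product of the monodromy matrices is the identity, and the sum of all exponents is zero. Conversely, any such collection defines, for each value of the times, a vector bundle of degree zero on $\PP^1$ with a meromorphic connection. It comes from a system (\ref{sys}) exactly when this bundle is trivial. By the work of Miwa, Malgrange and Palmer \cite{Mi,Mal,Pal}, if the bundle is trivial for {\it one} value of the times, then it is trivial outside the zero divisor of the tau-function, and $\cM$ defines a meromorphic solution of the deformation equations. But the bundle may be non-trivial for {\it all} values of the times. So the following problem arises: which monodromy data belong to a solution?

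The known results on Hilbert's 21st problem and its generalizations \cite{AB,EV,BMM,GV} do not answer this question, because there one is free to shift the exponents by integers, or to raise the order of a pole. With the exponents prescribed, irreducible data of rank two always occur. This is due to Bolibruch \cite{Bol} in the Fuchsian case and to Heu \cite{Heu} in general. Heu also treated surfaces of genus $g>0$, where triviality is replaced by semistability. Biswas, Heu and Hurtubise \cite{BHH1,BHH2} took up the question of generic semistability in arbitrary rank, for logarithmic and for irregular connections. Landesman and Litt \cite{LL} showed by counterexamples that the general positive answer stated there does not hold. For irreducible logarithmic connections they proved that consecutive Harder--Narasimhan slopes of the generic deformation differ by at most one, and they obtained semistability for $m<2\sqrt{g+1}$. On the sphere the last condition leaves only $m=1$.

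In this paper we solve the problem in every rank, for reducible as well as irreducible data, whenever an irregular pole is present. In every genus we obtain a semistability theorem with no bound on the rank.

Let us call a subspace $W$ of the space of solutions {\it invariant} if it is preserved by the monodromy and if, at each irregular pole, there is a set $J$ of labels such that $W$ is spanned by the columns with labels in $J$ of every canonical solution at that pole. The exponents of $W$ at this pole are the $\Lambda_{jj}$, $j\in J$. Its exponents at a simple pole are those of a Levelt basis of $W$. Let $\sigma(W)$ be the sum of the exponents of $W$ over all poles. These notions depend only on $\cM$.

\begin{thm}\label{main}
Monodromy data $\cM$ with at least one irregular pole belong to a solution of the Jimbo--Miwa--Ueno equations if and only if
\begin{equation}\label{ineq}
\sigma(W)\leq 0\quad\hbox{for every invariant subspace } W.
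\end{equation}
More precisely, assume (\ref{ineq}), start from arbitrary values of the times, and at one irregular pole replace $q_i$ by $q_i+t_i/x$, $i=1,\dots,m$. Then a system (\ref{sys}) with the data $\cM$ exists for all small $t$ outside a proper analytic subset. If $\cM$ has no non-zero proper invariant subspace, it exists for $t=(t_1,0,\dots,0)$ with any sufficiently small $t_1\neq0$.
\end{thm}

We deduce this from a more general statement. Let $X$ be a compact Riemann surface of genus $g$, with canonical bundle $K$. Let $E$ be a vector bundle of rank $m$ on $X$ with an arbitrary meromorphic connection $\nabla$. We write locally $\nabla=d-A(x)dx$; residues and leading coefficients will be those of $A$. A subbundle is {\it invariant} if $\nabla$ preserves its meromorphic sections. The connection is {\it irreducible} if the only invariant subbundles are $0$ and $E$.

\begin{df}\label{simple}
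A {\it simple direction} of $(E,\nabla)$ is one of the following:
\begin{itemize}
\item[(I)] a pole of order $r+1\geq 2$, together with a simple eigenvalue of the coefficient of $x^{-r-1}$;
\item[(F)] a simple pole whose residue has rank one and whose trace is not a non-zero integer.
\end{itemize}
A quotient $F/F'$ of invariant subbundles {\it carries} the direction if its own coefficient of $x^{-r-1}$ has the chosen eigenvalue, in case (I), or if its residue is non-zero, in case (F). A set of simple directions is {\it complete} if every non-zero quotient $F/F'$ carries one of them.
\end{df}

For an irreducible connection any one simple direction is a complete set. The $m$ eigenvalues at an irregular pole of (\ref{sys}) always form a complete set.

Each simple direction gives one time $t_i$. In case (I) the corresponding exponential factor $q$ becomes $q+t_i/x$. In case (F) the pole moves from $x=0$ to $x=t_i$. The surface and all other singularities stay fixed. Thus $s$ directions define an isomonodromic deformation $(E_t,\nabla)$ over a small polydisc $T\subset\C^s$. We construct it in Section 2.

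\begin{thm}\label{coh}
Let $E_t$ be the deformation along a complete set of simple directions, and let $M$ be any line bundle on $X$. For $t$ outside a proper analytic subset of $T$,
\begin{equation}\label{formula}
h^0(X,E_t\otimes M)=\max_F\ \chi(F\otimes M),
\end{equation}
where $F$ runs over the invariant subbundles of $E$, including $0$ and $E$.
\end{thm}

Here $\chi=h^0-h^1$ is given by the Riemann--Roch formula. In particular,

\begin{cor}\label{semi}
In the setting of Theorem \ref{coh}, suppose that no invariant subbundle has slope greater than $\alpha=\deg E/m$. Then, for $t$ outside a proper analytic subset, all Harder--Narasimhan slopes of $E_t$ lie between $\lfloor\alpha\rfloor$ and $\lceil\alpha\rceil$. If $\alpha$ is an integer, $E_t$ is semistable.
\end{cor}

So an irreducible connection of degree zero, of any rank, acquires a semistable underlying bundle as soon as one simple direction is moved.

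Our use of sums of exponents follows the paper of Dubrovin and Mazzocco \cite{DM} on reductions of the Schlesinger equations. They bring the sum of the exponents of an invariant subspace to zero by a chain of elementary gauge transformations. Each step requires division by one coefficient in the expansion of the fundamental matrix. By differentiating along the deformation they show that this coefficient vanishes identically only if the corresponding entries of the system vanish. Such a coefficient is the obstruction to triviality for one elementary modification of a trivial bundle. We prove a similar dichotomy for the whole obstruction, that is, to the cohomology of an arbitrary bundle. The $i$-th simple direction determines a formal vector $v_i$ and a formal covector $\ell_i$ at its pole, both spanning invariant lines, and the dichotomy takes the following form.

\begin{lm}\label{key}
Let an invariant subbundle $F$ carry the $i$-th direction, and let $F_t\subset E_t$ be its deformation. Suppose that $h^0(F_t\otimes M)$ is constant near $t=t^0$. Then either $\ell_i$ annihilates the full Taylor series of every section of $F_{t^0}\otimes M$, or the full Taylor series of every section of $F_{t^0}^*\otimes M^{-1}\otimes K$ annihilates $v_i$.
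\end{lm}

The first order part of this lemma is the usual obstruction to deforming a section. Related first order arguments for subbundles are used in \cite{Heu,BHH1,LL}. For $m=1$ and a direction of type (I), Theorem \ref{coh} is the known fact that the first KP flow does not stay inside the theta divisor, see Segal and Wilson \cite[\S8]{SW}. The inequalities (\ref{ineq}) are analogous to the polyhedral description of the support of a multicomponent KP tau-function in \cite{KL}.

Our first application is to Frobenius manifolds. Dubrovin \cite{Dub} attaches to a semisimple Frobenius manifold of dimension $m$, with diagonalizable grading operator, the following data: a symmetric invertible matrix $\eta$, a diagonal matrix $\mu$ with a marked eigenvector $e$, a finite sum $R=R_1+R_2+\cdots$, a unipotent upper triangular Stokes matrix $S$ and a connection matrix $C$. In the conventions of \cite{CDG} they satisfy
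\begin{equation}\label{frobdata}
\begin{gathered}
\mu\eta+\eta\mu=0,\qquad [\mu,R_k]=kR_k,\qquad R_k^T\eta=(-1)^{k+1}\eta R_k,\\
S^{-1}=C^T\eta\, e^{\pi i\mu}e^{\pi iR}\,C.
\end{gathered}
\end{equation}
Let $U={\rm diag}\,(u_1,\dots,u_m)$, where ${\rm Re}\,u_1>\dots>{\rm Re}\,u_m$. To recover the manifold one must find an entire invertible matrix $\Psi(z)$ such that
\begin{equation}\label{RH}
Y_+=\Psi(z)z^\mu z^RC,\quad Y_-=Y_+S\quad\hbox{satisfy}\quad Y_\pm e^{-zU}\to1
\end{equation}
as $z\to\infty$ in $0\le\arg z\le\pi$ and in $\pi\le\arg z\le2\pi$ respectively. Dubrovin's reconstruction theorem assumes that this problem is solvable at some point $u$. We show that this assumption always holds. For an invariant subspace $W$, spanned by the columns of $Y_+$ with labels in $J$, let $W_0\subset\C^m$ be the limit as $z\to0$ of the span of the same columns of $z^\mu z^RC$.

\begin{thm}\label{frob}
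(i) For all data satisfying (\ref{frobdata}), the problem (\ref{RH}) is solvable for $u$ outside a proper analytic subset.

\noindent (ii) The data belong to a semisimple Frobenius manifold if and only if $e\notin W_0$ for every proper invariant subspace $W$ with $\sigma(W)=0$.

\noindent (iii) Let $S$ be any unipotent upper triangular complex matrix whose graph, with an edge $\{i,j\}$ whenever $S_{ij}\neq0$, is connected. Then $S$ is the Stokes matrix of a semisimple Frobenius manifold.
\end{thm}

Let us now turn to the Schlesinger equations. For purely Fuchsian data the condition (\ref{ineq}) is not sufficient, see Example \ref{sym}. For irreducible data, however, a single residue controls the size of the failure. Recall that a matrix is {\it non-resonant} if no two of its eigenvalues differ by a non-zero integer.

\begin{thm}\label{fuchs}
Consider an irreducible logarithmic connection on $\PP^1$ with poles among $u_1,\dots,u_n,\infty$. Suppose that the residue $A_1$ at $u_1$ is non-resonant and not scalar. Let $c$ be an eigenvalue of $A_1$, and put $\rho={\rm rank}\,(A_1-c)$. Then the splitting type $\cO(k_1)\oplus\dots\oplus\cO(k_m)$, $k_1\geq\dots\geq k_m$, of the generic Schlesinger deformation satisfies
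$$
k_1-k_m\leq\rho .
$$
This bound is attained for every $\rho\geq1$.
\end{thm}

The estimate of \cite{LL} quoted above gives $k_1-k_m\leq m-1$, which is the largest possible value of $\rho$. At the end of the paper we give applications to branched coverings and to variations of Hodge structure.

Two questions remain open. We do not have a necessary and sufficient condition for general Fuchsian data. For $g>0$ we do not know whether Corollary \ref{semi} can be improved to semistability when $\alpha$ is not an integer.

\section{Isomonodromic deformations along simple directions.}

Here we recall the classical results that we need and construct the family $E_t$. We give the construction in full because no assumption is made on the remaining eigenvalues at a pole of type (I).

\subsection{Monodromy data and local structure.}

We use the Riemann--Hilbert--Birkhoff correspondence in the following form, see \cite{Mal,Sib,PS,AB,BMM}.

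\begin{thm}\label{RHB}
For fixed times, every collection $\cM$ is the monodromy data of a bundle with connection $(E,\nabla)$ on $\PP^1$, unique up to isomorphism. It is the monodromy data of a system (\ref{sys}) if and only if $E$ is trivial. Taking horizontal sections gives a bijection from invariant subbundles $F$ to invariant subspaces $W$, and $\deg F=\sigma(W)$.
\end{thm}

We also use the summability theorem for systems with one positive slope, see \cite[Chapter 7]{PS}.

\begin{thm}\label{sum}
Suppose that all non-zero exponential factors of a meromorphic linear system at $x=0$ have the same degree $r\geq1$ in $1/x$.

\noindent (i) For every ray, with finitely many exceptions, a formal power series solution is the asymptotic expansion of a true solution in a sector of opening greater than $\pi/r$ bisected by this ray.

\noindent (ii) A solution with zero asymptotic expansion in an open sector is $O(e^{-c|x|^{-r}})$, for some $c>0$, in each closed subsector. It vanishes if the opening exceeds $\pi/r$.
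\end{thm}

Let a simple direction be given at $x=0$. A hat over a bundle will denote its formal completion at this point.

In case (I), the formal splitting lemma gives $v\in\hat E$ and $\ell\in\hat E^*$ with $\ell(v)=1$ such that
$$
v\,x^\lambda e^{q}\quad\hbox{and}\quad \ell\,x^{-\lambda}e^{-q}
$$
are formal horizontal sections, for some $\lambda\in\C$ and some polynomial $q$ in $1/x$. Since the eigenvalue is simple, every exponential factor $q'$ of $\ker\ell$ satisfies $\deg(q'-q)=r$. We put $\Pi=v\otimes\ell$.

In case (F) the residue is non-resonant. So in a suitable holomorphic frame
$$
\nabla=d-\Pi\,\frac{dx}{x},\qquad \Pi=v\otimes\ell,
$$
with constant $v$ and $\ell$. The number $\theta=\ell(v)$ is not a non-zero integer.

In both cases $\ker\ell$ and the line spanned by $v$ are invariant.

\begin{lm}\label{alt}
For an invariant subbundle $F$, either $\ell$ vanishes on $\hat F$ or $v\in\hat F$. In case (F), $F$ is a constant $\Pi$-invariant subspace in the above frame.
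\end{lm}

\begin{proof}
In case (I) the two summands of $\hat E=\C[[x]]v\oplus\ker\ell$ have no common composition factor over $\C((x))$. Hence $\hat F$ is the sum of its intersections with them. In case (F) the horizontal sections are $x^\Pi c$, $c\in\C^m$, and the monodromy is $e^{2\pi i\Pi}=1+\kappa\Pi$ with $\kappa\neq0$. The vectors $c$ giving sections of $F$ therefore form a $\Pi$-invariant subspace, and $x^\Pi$ preserves it.
\end{proof}

It follows that
\begin{equation}\label{carry}
F/F'\ \hbox{carries the direction}\quad\Longleftrightarrow\quad \ell|_{\hat F}\neq0\ \hbox{ and }\ v\notin\hat F'.
\end{equation}

\begin{lm}\label{finite}
If $(E,\nabla)$ has a complete set of simple directions, it has only finitely many invariant subbundles.
\end{lm}

\begin{proof}
We show that an invariant subbundle is determined by the directions it carries. Let $F$ and $F'$ carry the same directions, and let $F''$ be the subbundle generated by both. If $F''\neq F$, then $F''/F$ carries some direction $i$, so $v_i\notin\hat F$. Moreover $\ell_i$ is non-zero on one of $\hat F$, $\hat F'$, hence on both. This contradicts Lemma \ref{alt}. So $F''=F$, and likewise $F''=F'$.
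\end{proof}

\subsection{Construction of the deformation.}

Fix $s$ simple directions. Near the pole of the $i$-th one put $\xi=x$ in case (I) and $\xi=x-t_i$ in case (F). Let $P_i\subset X\times T$ be the divisor $\xi=0$.

\begin{lm}\label{family}
For a small polydisc $T\ni0$ there is a bundle $\cE$ on $X\times T$ with a flat meromorphic connection $\nabla$, whose restriction $E_t$ to $X\times\{t\}$ is the given one at $t=0$, with the following properties.

\noindent (a) The operator $\nabla_i=\nabla_{\partial/\partial t_i}$ is holomorphic outside $P_i$ and has a simple pole along $P_i$. Local sections have Taylor series in $\xi$ with coefficients holomorphic in $t$. On these series the connection acts as
\begin{equation}\label{local}
d-A(x)dx-\sum_j d\Big(\frac{t_j}{x}\Big)\Pi_j\quad\hbox{in case (I)},\qquad
d-\Pi_i\frac{d\xi}{\xi}\quad\hbox{in case (F)}.
\end{equation}
The sum is over the chosen directions at the same pole.

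\noindent (b) Every invariant subbundle $F\subset E$ extends to an invariant subbundle $\cF\subset\cE$ whose fibres have the same completions $\hat F$ along the $P_i$. For each $t$, every invariant subbundle of $E_t$ is one of the restrictions $F_t$.

\noindent (c) In the setting of Theorem \ref{main}, the monodromy data of $E_t$ do not depend on $t$.
\end{lm}

\begin{proof}
Outside small discs $\Delta$ around the poles in question we take the constant family. It remains to describe $\cE$ over each $\Delta\times T$.

In case (F) take the trivial bundle with the connection in (\ref{local}). Glue it to the constant family near $\partial\Delta$ by $(1-t_i/x)^{\Pi_i}$, which takes $x^{\Pi_i}$ to $(x-t_i)^{\Pi_i}$. Then (a) is clear. By Lemma \ref{alt}, the invariant subbundles of both $E$ and $E_t$ over $\Delta$ are the constant $\Pi_i$-invariant subspaces. The gluing preserves them, which gives (b) at this pole.

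Consider case (I). Theorem \ref{sum} applies to the systems satisfied by $v_j$ and $\ell_j$. Cover the punctured disc by the interiors of finitely many closed sectors $\Sigma_\nu$ of opening greater than $\pi/r$, such that $v_j$ and $\ell_j$ have sums $v_{j\nu}$ and $\ell_{j\nu}$ in slightly larger sectors. By Theorem \ref{sum}(ii), $\ell_{j\nu}(v_{k\nu})=\delta_{jk}$. So the $\Pi_{j\nu}=v_{j\nu}\otimes\ell_{j\nu}$ are commuting horizontal projectors on $\Sigma_\nu$.

These projectors preserve every invariant subbundle $F$. Indeed, if $v_j\in\hat F$, the image of $v_{j\nu}$ in $E/F$ has zero expansion, and so vanishes by Theorem \ref{sum}(ii). Otherwise $\ell_j$ vanishes on $\hat F$, and for the same reason $\ell_{j\nu}$ vanishes on $F$.

Call a smooth function {\it negligible} if it is holomorphic in $t$ and, for some $c>0$, it and each of its derivatives are $O(e^{-c/|x|})$. The differences $\Pi_{j\nu}-\Pi_{j\nu'}$ are negligible on $\Sigma_\nu\cap\Sigma_{\nu'}$. Choose a partition of unity $\varphi_\nu(\arg x)$ subordinate to the sectors, and put
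$$
\tilde\Pi_j=\sum_\nu\varphi_\nu\Pi_{j\nu},\qquad
\Xi=\sum_j\frac{t_j}{x}\tilde\Pi_j,\qquad
\Xi_\nu=\sum_j\frac{t_j}{x}\Pi_{j\nu},\qquad G=e^{\Xi}.
$$
The endomorphism $\tilde\Pi_j$ is smooth on the whole disc, with Taylor series $\Pi_j$. On $\Sigma_\nu$ the difference $\Xi-\Xi_\nu$ is negligible, while $\Xi$ and $\Xi_\nu$ are $O(|t|/|x|)$. The identity
$$
e^{\Xi}e^{-\Xi_\nu}-1=\int_0^1e^{y\Xi}(\Xi-\Xi_\nu)e^{-y\Xi_\nu}\,dy
$$
shows that, for $T$ small enough,
\begin{equation}\label{Gnu}
G=(1+\hbox{negligible})\,e^{\Xi_\nu}\quad\hbox{on }\Sigma_\nu\times T.
\end{equation}

Let $D$ be the smooth flat connection of the constant family over $(\Delta\setminus0)\times T$, including its $\bar\partial$-part. By (\ref{Gnu}),
\begin{equation}\label{GDG}
G\circ D\circ G^{-1}=D-\sum_jd\Big(\frac{t_j}{x}\Big)\tilde\Pi_j+\varepsilon,
\end{equation}
where the form $\varepsilon$ has negligible coefficients and contains no $d\bar t_j$. The $(0,1)$-part of (\ref{GDG}) extends smoothly across $x=0$, and it is integrable by continuity. By the Koszul--Malgrange integrability theorem it defines a holomorphic structure on the smooth bundle $E|_\Delta\times T$. This is $\cE$ over $\Delta\times T$. We glue it to the constant family by $G$.

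If $f$ is a holomorphic section, then $x^{r+1}\nabla_{\partial/\partial x}f$ and $x\nabla_jf$ are smooth, and holomorphic for $x\neq0$. Hence they are holomorphic. Since $\varepsilon$ is negligible, the Taylor series of $f$ at $x=0$ contains no $\bar x$, and the connection acts on it by (\ref{local}). This proves (a). By (\ref{Gnu}), the sums of $v_j$ and $\ell_j$ for the connection on $E_t$ are
\begin{equation}\label{newsums}
e^{-t_j/x}Gv_{j\nu}\quad\hbox{and}\quad e^{t_j/x}\ell_{j\nu}G^{-1}.
\end{equation}

An invariant subbundle $F\subset E$ is preserved by the $\Pi_{j\nu}$, hence by $G$. So the smooth subbundle $F|_\Delta\times T$ is invariant under (\ref{GDG}), and it defines $\cF$. Conversely, let $F'\subset E_t$ be invariant. By (\ref{newsums}) and the argument given above, $F'$ is preserved by the projectors $G\Pi_{j\nu}G^{-1}$. It is then preserved by $G\Xi G^{-1}=\Xi$, and so by $G$. Thus $F'=G^{-1}F'$ is $D$-invariant. Being smooth at $x=0$, it is a holomorphic invariant subbundle of $E|_\Delta$. Together with case (F), this proves (b).

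Finally, in the setting of Theorem \ref{main} take the $\Sigma_\nu$ inside the Stokes sectors. By (\ref{Gnu}), multiplication on the left by $G$ takes the canonical solutions of $E$ to those of $E_t$, with the same $\Lambda$. It does not change the constant matrices relating them to each other and to the solutions at the other poles. This proves (c).
\end{proof}

\section{Solvability of the inverse monodromy problem.}

\subsection{Cohomology of the generic deformation.}

We start with the main lemma.

\begin{proof}[Proof of Lemma \ref{key}]
By Riemann--Roch and Serre duality, $h^0(F_t^*\otimes M^{-1}\otimes K)$ is also constant near $t^0$. Take a small polydisc $T'\ni t^0$ and put
$$
H=H^0(X\times T',\cF\otimes M),\qquad H'=H^0(X\times T',\cF^*\otimes M^{-1}\otimes K).
$$
By Grauert's base change theorem, all sections over $X\times\{t^0\}$ extend to elements of $H$ and $H'$. The operator $\nabla_i$ acts on meromorphic sections of both bundles, because $M$ and $K$ do not depend on $t$. Near $P_i$ we trivialize $M$ and $K$ independently of $t$. For $f\in H$ and $f'\in H'$ we then have scalar Taylor series $\ell_i(f)$ and $f'(v_i)$ in $\xi$. The second is defined since $v_i\in\hat F$.

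For fixed $t$, the pairing $f'(\nabla_if)$ is a meromorphic one-form on $X$ whose only possible pole is a simple pole at $P_i$. Its residue must vanish. By (\ref{local}) this says that
$$
\ell_i(f)\big|_{\xi=0}\cdot f'(v_i)\big|_{\xi=0}=0 .
$$
Both factors are holomorphic functions on $T'$. Hence either the first vanishes identically for all $f\in H$, or the second does so for all $f'\in H'$.

Assume the first alternative. Then $\nabla_if$ has no pole, so $\nabla_iH\subset H$. Suppose that some series $\ell_i(f)$ is non-zero, and choose one of the least possible order:
$$
\ell_i(f)=a(t)\,\xi^k+O(\xi^{k+1}),\qquad a\not\equiv0,\quad k\geq1.
$$
By (\ref{local}),
$$
\ell_i(\nabla_if)=\left\{
\begin{array}{ll}
\Big(\dfrac{\partial}{\partial t_i}-\dfrac1x\Big)\ell_i(f)=-a\,\xi^{k-1}+O(\xi^k)&\hbox{in case (I)},\\[10pt]
\Big(\dfrac{\partial}{\partial t_i}+\dfrac{\theta}{x-t_i}\Big)\ell_i(f)=(\theta-k)\,a\,\xi^{k-1}+O(\xi^k)&\hbox{in case (F)}.
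\end{array}\right.
$$
As $\theta\neq k$, this contradicts the choice of $k$. So $\ell_i(f)=0$ for all $f\in H$.

Under the second alternative $\nabla_iH'\subset H'$, and the same argument applies to the series $f'(v_i)$. The leading coefficient is now multiplied by $1$ in case (I) and by $-\theta-k\neq0$ in case (F).
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
For every invariant $F$ and every $t$, Lemma \ref{family}(b) gives
$$
h^0(E_t\otimes M)\geq h^0(F_t\otimes M)\geq\chi(F\otimes M).
$$
By the semicontinuity theorem it suffices to find one $t^0$ and one $F$ for which both inequalities are equalities.

By Lemma \ref{finite} we can choose $t^0$ near which $h^0(F_t\otimes M)$ is constant for all invariant $F$. Using meromorphic trivializations of $M$ and $K$, we regard sections of twisted bundles as meromorphic sections of the untwisted ones. The sections of $E_{t^0}\otimes M$ and all their covariant derivatives along $X$ generate an invariant subbundle of $E_{t^0}$. By Lemma \ref{family}(b) it is $F_{t^0}$ for some $F$. Clearly $h^0(E_{t^0}\otimes M)=h^0(F_{t^0}\otimes M)$. It remains to prove that $h^1(F_{t^0}\otimes M)=0$.

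Suppose not. Then the sections of $F_{t^0}^*\otimes M^{-1}\otimes K$ and their covariant derivatives generate a non-zero invariant subbundle of $F_{t^0}^*$. Its annihilator is $F'_{t^0}$ for some invariant $F'\subsetneq F$. By completeness, $F/F'$ carries some direction $i$. By (\ref{carry}),
\begin{equation}\label{contra}
\ell_i|_{\hat F}\neq0,\qquad v_i\notin\hat F'.
\end{equation}
Now apply Lemma \ref{key} to $F$. If $\ell_i$ annihilates all sections of $F_{t^0}\otimes M$, it annihilates their covariant derivatives too, since $\ker\ell_i$ is invariant. Then $\ell_i$ vanishes on $\hat F$. If all sections of $F_{t^0}^*\otimes M^{-1}\otimes K$ annihilate $v_i$, so do their covariant derivatives, since $v_i$ spans an invariant line. Then $v_i\in\hat F'$. Both conclusions contradict (\ref{contra}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{semi}]
Take $\deg M=g-1-\lceil\alpha\rceil$. Then $\chi(F\otimes M)\leq0$ for all invariant $F$, so $h^0(E_t\otimes M)=0$ for generic $t$. Every subbundle of $E_t\otimes M$ then has $\chi\leq0$. This means that every subbundle of $E_t$ has slope at most $\lceil\alpha\rceil$.

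Next take $\deg M=g-1-\lfloor\alpha\rfloor$. Then $\chi(E\otimes M)\geq0$, and
$$
\chi(F\otimes M)\leq\frac{{\rm rank}\,F}{m}\,\chi(E\otimes M)\leq\chi(E\otimes M)
$$
for all invariant $F$. So $h^1(E_t\otimes M)=0$ for generic $t$. Every quotient of $E_t\otimes M$ then has $\chi\geq0$, and every quotient bundle of $E_t$ has slope at least $\lfloor\alpha\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A subbundle of a trivial bundle has non-positive degree, so (\ref{ineq}) is necessary by Theorem \ref{RHB}. This half is classical, cf.\ \cite[Lemma 5.2.2]{AB}.

Conversely, let $(E,\nabla)$ correspond to $\cM$ at the initial times. It has degree zero, and (\ref{ineq}) says that its invariant subbundles have non-positive degree. The $m$ directions at the chosen pole form a complete set. By Corollary \ref{semi}, $E_t$ is semistable of degree zero outside a proper analytic subset, and on $\PP^1$ this means trivial. By Lemma \ref{family}(c) its monodromy data are $\cM$. Trivializing $\cE$ near such a point gives a system (\ref{sys}), and its isomonodromic deformation is the required solution. If $\cM$ is irreducible, the first direction alone is a complete set, and a proper analytic subset of a disc is discrete.
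\end{proof}

\subsection{Semisimple Frobenius manifolds.}

We use Dubrovin's reconstruction theorem \cite[Lecture 4]{Dub} in the following form. Where (\ref{RH}) is solvable, the solution is unique and holomorphic in $u$. There is a symmetric matrix $\gamma(u)$ such that $Y_\pm$ and the vector $\psi=\Psi(0)e$ satisfy
\begin{equation}\label{DE}
\frac{dY_\pm}{dz}=\Big(U+\frac{[\gamma,U]}{z}\Big)Y_\pm,\qquad
\frac{\partial\psi_i}{\partial u_j}=\gamma_{ij}\psi_j\quad(i\neq j).
\end{equation}
Near a point where all $\psi_i\neq0$, the metric $\sum\psi_i^2du_i^2$ is that of a semisimple Frobenius manifold with the given data. Every manifold with these data is obtained locally in this way.

\begin{proof}[Proof of Theorem \ref{frob}]
(i) Put $Z(z)=z^\mu z^RC$. The relations (\ref{frobdata}) give $R^T\eta e^{\pi i\mu}=-\eta e^{\pi i\mu}R$, and therefore
\begin{equation}\label{pair}
Z(z)^T\eta\,Z(e^{\pi i}z)=S^{-1}.
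\end{equation}
It follows that $Z(e^{2\pi i}z)=Z(z)S^TS^{-1}$, so that $Y_-(e^{2\pi i}z)=Y_+(z)S^T$. Also ${\rm tr}\,\mu=0$. Thus (\ref{RH}) is the inverse problem for monodromy data with Levelt pair $(\mu,R)$ at $z=0$ and with an irregular pole at $x=1/z=0$. At that pole $q_i=u_i/x$, the exponents are zero, and the Stokes matrices are given by $S$ and $S^T$. By Theorem \ref{main} we only have to check (\ref{ineq}).

Let $W$ be invariant, with set of labels $J$, and let $Z_J$ consist of the corresponding columns of $Z$. A Levelt basis of $W$ gives
$$
Z_J(z)=P(z)\,z^{\Lambda'}z^{R'}C',
$$
where $P$ is holomorphic and of rank $|J|$ at $z=0$, $R'$ is nilpotent, $C'$ is invertible and ${\rm tr}\,\Lambda'=\sigma(W)$. The principal minors of $S^{-1}$ equal $1$. Taking the minor with labels $J$ in (\ref{pair}), we get
$$
{\rm const}\cdot z^{2\sigma(W)}\det\big(P(z)^T\eta P(-z)\big)=1 .
$$
The determinant is holomorphic at $z=0$. Hence $\sigma(W)\leq0$.

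(ii) Work in a polydisc where (\ref{RH}) is solvable. The fibre at $z=0$ of the subbundle attached to $W$ is $\Psi(0)W_0$. Suppose that $W$ is proper, $\sigma(W)=0$ and $e\in W_0$. A subbundle of degree zero of a trivial bundle is constant, and this one equals the coordinate subspace $\C^J$ at $z=\infty$. So $\psi\in\C^J$ wherever (\ref{RH}) is solvable, and there is no Frobenius manifold with these data.

Conversely, suppose that some $\psi_i$ vanishes identically, and let $J$ be the set of $j$ with $\psi_j\not\equiv0$. By (\ref{DE}), $\gamma_{ij}=0$ for $i\notin J$, $j\in J$. So the constant subbundle $\C^J$ is invariant. It is proper, has degree zero and contains $\psi$. The corresponding $W$ has $\sigma(W)=0$ and $e\in W_0$.

(iii) An invariant subspace gives a coordinate subspace preserved by $S$ and $S^T$. If the graph is connected, it is $0$ or $\C^m$. By (ii) it therefore suffices to complete $S$ to data satisfying (\ref{frobdata}), with any eigenvector $e$.

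The matrix $S^TS^{-1}$ preserves the bilinear form $S^{-1}$. Write its Jordan decomposition as $\tau e^{2\pi iN}$, with $\tau$ semisimple and $N$ nilpotent, and put $B=S^{-1}e^{-\pi iN}$. Then $\tau$ preserves $B$, the matrix $N$ is skew for $B$, and $B^T=B\tau^{-1}$. So $B$ is symmetric on the eigenspace $\tau=1$ and alternating on the eigenspace $\tau=-1$, and it puts the other eigenspaces in duality in pairs. Its automorphism group is a product of orthogonal, symplectic and general linear groups.

Include $N$ in an $sl_2$-triple in the Lie algebra of this group, with $[h,N]=2N$; if $N=0$, take $h=0$. The centralizer of the triple is again a product of classical groups, acting on the multiplicity spaces of the irreducible $sl_2$-modules in the eigenspaces of $\tau$. The invariant form on an irreducible module is symmetric if its dimension is odd and alternating if it is even. Hence $\tau e^{-\pi ih}$ equals $1$ in each orthogonal factor, $-1$ in each symplectic factor, and a scalar in each general linear factor. It can therefore be written as $e^{2\pi i\nu}$, with $\nu$ semisimple in the Lie algebra of the centralizer.

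Put $\mu=h/2+\nu$, $R=R_1=N$ and $\eta=Be^{-\pi i\mu}$. Then $\mu$ is semisimple and skew for $B$ and $\eta$. Moreover $[\mu,R]=R$ and $e^{2\pi i\mu}=\tau$, so
$$
\eta^T=Be^{\pi i\mu}\tau^{-1}=\eta,\qquad R^T\eta=-BRe^{-\pi i\mu}=\eta R,\qquad \eta e^{\pi i\mu}e^{\pi iR}=S^{-1}.
$$
Passing to an eigenbasis of $\mu$ gives (\ref{frobdata}), with $C$ the matrix of the change of coordinates.
\end{proof}

\subsection{Residues of higher rank.}

We now prove the bound of Theorem \ref{fuchs}. Its sharpness is shown in Example \ref{sym}.

Multiplying all solutions by $(z-u_1)^{-c}$ changes two residues by scalars and does not change the bundle. So we may assume that the residue at $u_1$ is a matrix $\Pi$ of rank $\rho\geq1$ with no non-zero integer eigenvalue.

Let $\cE$ be the Schlesinger family \cite{Mal}. It is constant near $z=\infty$, and near $z=u_j$ it is the pull-back of a fixed connection by the function $z-u_j$. Therefore $\nabla_j=\nabla_{\partial/\partial u_j}$ has only a simple pole along $z=u_j$, and
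$$
\nabla_0=\nabla_{\partial/\partial z}+\nabla_1+\dots+\nabla_n
$$
is holomorphic. Near $\xi=z-u_1=0$ we use a frame in which $\nabla=d-\Pi\,d\xi/\xi$. In this frame $\Pi$ is a horizontal endomorphism.

We may assume $k_1-k_m\geq2$. Choose a polydisc $T'$ on which the splitting type is the generic one. Let $H_k$ be the space of sections of $\cE$ over $\PP^1\times T'$ with a pole of order at most $k$ at infinity. Then
\begin{equation}\label{trans}
\nabla_0H_k\subset H_k,\qquad (z-u_j)\nabla_jH_k\subset H_{k+1}.
\end{equation}
Let $L_k(u)\subset{\rm im}\,\Pi$ be the space of values of $\Pi f$ at $\xi=0$, for $f\in H_k$. After shrinking $T'$, each $L_k$ is a trivial bundle of some rank $d_k$, with a basis coming from $H_k$. We claim that
\begin{equation}\label{claim}
0<d_k<\rho\quad\hbox{and}\quad d_k<d_{k+1}\qquad\hbox{for }-k_1\leq k\leq-k_m-2 .
\end{equation}
This produces $k_1-k_m-1$ distinct integers between $1$ and $\rho-1$, and so proves the bound. Note that for these $k$ both $H^0(E_u(k))$ and $H^1(E_u(k))$ are non-zero.

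If $d_k=0$, then $\nabla_1H_k\subset H_k$. For a holomorphic $w$ and an integer $\omega\geq1$,
\begin{equation}\label{lower}
\nabla_1(\xi^\omega w)=\xi^{\omega-1}(\Pi-\omega)w+O(\xi^\omega),
\end{equation}
and $\Pi-\omega$ is invertible. As in Lemma \ref{key}, it follows that $\Pi f=0$ identically for all $f\in H_k$. This contradicts irreducibility. So $d_k>0$. The same argument for the dual bundle gives a section $f'$ of $\cE^*(-k)\otimes K$ with $f'\Pi|_{\xi=0}\not\equiv0$. By the residue theorem applied to $f'(\nabla_1f)$, the value of $f'$ at $\xi=0$ annihilates $L_k$. So $d_k<\rho$.

Suppose now that $L_k=L_{k+1}$. Choose $f_1,\dots,f_d\in H_k$ giving a basis of $L_k$. Near $\xi=0$ the sections $\Pi f_a$ span a subbundle $\cB$ of the constant bundle ${\rm im}\,\Pi$. By (\ref{trans}), $\xi\nabla_1f_a\in H_{k+1}$. The value of $\Pi\,\xi\nabla_1f_a$ at $\xi=0$ is that of $\Pi^2f_a$. Hence $\Pi$ preserves $L_k$.

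Let $\omega$ be the least order of vanishing along $\xi=0$ of the classes $\Pi f$ modulo $\cB$, for $f\in H_{k+1}$. Then $\omega\geq1$. Suppose that $\omega$ is finite and attained by $f$. Subtracting a combination of the $f_a$ with coefficients in $\cO(T')$, we may assume that $\Pi f$ vanishes at $\xi=0$. Then $\nabla_1f\in H_{k+1}$, and
$$
\Pi f=\xi\sum_ac_a\,\Pi f_a+\xi^\omega w,
$$
where $c_a$ and $w$ are holomorphic and $w|_{\xi=0}$ does not lie identically in $L_k$. Apply $\nabla_1$ and use (\ref{lower}). Modulo $\cB$ we obtain
$$
\Pi\nabla_1f\equiv\sum_ac_a\,\Pi(\xi\nabla_1f_a)+\xi^{\omega-1}(\Pi-\omega)w+O(\xi^\omega).
$$
The left side and the sum both have order at least $\omega$ modulo $\cB$. Therefore $(\Pi-\omega)w|_{\xi=0}\in L_k$. Since $\Pi-\omega$ is invertible and preserves $L_k$, this is a contradiction.

Thus $\Pi H_{k+1}\subset\cB$. By (\ref{trans}), $\cB$ is invariant under $\nabla_0,\dots,\nabla_n$, and hence under $\nabla_{\partial/\partial z}$. By irreducibility, the elements of $H_k$ and their covariant derivatives in $z$ span $E_u$ at a generic point. They are all mapped by $\Pi$ into $\cB$. So $d_k=\rho$, which we have excluded. This proves (\ref{claim}).\qed

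\subsection{Examples.}

\begin{exam}\label{sym}
Take a $2\times2$ Fuchsian system with at least three poles, with irrational differences of exponents, and with monodromy Zariski dense in $SL_2$. Raise one exponent by one. This gives a logarithmic connection on a bundle $E$ of degree one, so $k_1-k_2\geq1$ for every position of the poles. The connection on ${\rm Sym}^\rho E$ is irreducible. Its residues are non-resonant, with $\rho+1$ distinct eigenvalues. All its Schlesinger deformations have $k_1-k_m\geq\rho$, so Theorem \ref{fuchs} is sharp.

The bundle ${\rm Sym}^2E\otimes(\det E)^{-1}$ has degree zero and residues of rank two, and it never becomes trivial. Hence the irregular pole cannot be omitted from Theorem \ref{main}, and rank one cannot be replaced by rank two in Definition \ref{simple}.
\end{exam}

\begin{exam}
Let $\pi:Y\to\PP^1$ be a covering of degree $d$ with monodromy group $S_d$ and at least one simple branch point. The trace-free part of $\pi_*\cO_Y$ has an irreducible logarithmic connection. Its residue at that point has rank one and trace $-1/2$. By Corollary \ref{semi}, any sufficiently small non-zero displacement of this one branch point makes the bundle balanced, that is, $k_1-k_{d-1}\leq1$. The other branch points and their ramification are arbitrary. For a general covering, balancedness is a theorem of Ballico \cite{Bal}.
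\end{exam}

Finally, the argument by which Landesman and Litt pass from semistability to Hodge theory now applies without a bound on the rank, provided one local monodromy is a {\it transvection}, that is, a unipotent matrix differing from the identity by a matrix of rank one.

\begin{cor}
Let $D\subset X$ be a finite set. The following holds for all but countably many $p\in X\setminus D$. No local system on $X\setminus(D\cup\{p\})$ defined over $\overline{\mathbb Q}$, with unipotent monodromy around $D$ and a transvection around $p$, underlies a polarizable complex variation of Hodge structure.
\end{cor}

\begin{proof}
We use two standard facts, see \cite[\S4]{LL}. The local system of such a variation is a direct sum of irreducible ones, each of which again underlies a variation. If it is irreducible and not unitary, with unipotent local monodromy, then its Deligne extension is not semistable.

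The transvection occurs in one irreducible summand, and that summand is not unitary. Its Deligne extension has degree zero, and its residue at $p$ is nilpotent of rank one. Let $p$ vary in a disc in $X\setminus D$, with the representation fixed. By Corollary \ref{semi}, the positions for which the extension is not semistable form a discrete set. Countably many discs cover $X\setminus D$, and there are only countably many representations over $\overline{\mathbb Q}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
D.V. Anosov and A.A. Bolibruch.
\newblock {\em The Riemann--Hilbert Problem}.
\newblock Aspects of Mathematics E22, Vieweg, 1994.

\bibitem{Bal}
E.~Ballico.
\newblock A remark on linear series on general $k$-gonal curves.
\newblock {\em Boll. Un. Mat. Ital. A (7)}, \textbf{3}:195--197, 1989.

\bibitem{BHH1}
I.~Biswas, V.~Heu and J.~Hurtubise.
\newblock Isomonodromic deformations of logarithmic connections and stability.
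\newblock {\em Math. Ann.}, \textbf{366}:121--140, 2016.

\bibitem{BHH2}
I.~Biswas, V.~Heu and J.~Hurtubise.
\newblock Isomonodromic deformations of irregular connections and stability of bundles.
\newblock {\em Comm. Anal. Geom.}, \textbf{29}:1--18, 2021.

\bibitem{Bol}
A.A. Bolibruch.
\newblock The Riemann--Hilbert problem.
\newblock {\em Russian Math. Surveys}, \textbf{45}, no.~2, 1990.

\bibitem{BMM}
A.A. Bolibruch, S.~Malek and C.~Mitschi.
\newblock On the generalized Riemann--Hilbert problem with irregular singularities.
\newblock {\em Expo. Math.}, \textbf{24}:235--272, 2006.

\bibitem{CDG}
G.~Cotti, B.~Dubrovin and D.~Guzzetti.
\newblock Local moduli of semisimple Frobenius coalescent structures.
\newblock {\em SIGMA}, \textbf{16}:040, 2020.

\bibitem{Dub}
B.~Dubrovin.
\newblock Painlev\'e transcendents in two-dimensional topological field theory.
\newblock In {\em The Painlev\'e Property: One Century Later}, 287--412. Springer, 1999.

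\bibitem{DM}
B.~Dubrovin and M.~Mazzocco.
\newblock On the reductions and classical solutions of the Schlesinger equations.
\newblock In {\em Differential Equations and Quantum Groups}, IRMA Lect. Math. Theor. Phys. 9. EMS, 2007.

\bibitem{EV}
H.~Esnault and E.~Viehweg.
\newblock Semistable bundles on curves and irreducible representations of the fundamental group.
\newblock {\em Contemp. Math.}, \textbf{241}:129--138, 1999.

\bibitem{GV}
R.R. Gontsov and I.V. Vyugin.
\newblock Some addition to the generalized Riemann--Hilbert problem.
\newblock arXiv:0804.0609, 2008.

\bibitem{Heu}
V.~Heu.
\newblock Stability of rank 2 vector bundles along isomonodromic deformations.
\newblock {\em Math. Ann.}, \textbf{344}:463--490, 2009.

\bibitem{JMU}
M.~Jimbo, T.~Miwa and K.~Ueno.
\newblock Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I.
\newblock {\em Physica D}, \textbf{2}:306--352, 1981.

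\bibitem{KL}
V.G. Kac and J.W. van de Leur.
\newblock The $n$-component KP hierarchy and representation theory.
\newblock {\em J. Math. Phys.}, \textbf{44}:3245--3293, 2003.

\bibitem{LL}
A.~Landesman and D.~Litt.
\newblock Geometric local systems on very general curves and isomonodromy.
\newblock {\em J. Amer. Math. Soc.}, \textbf{37}:683--729, 2024.

\bibitem{Mal}
B.~Malgrange.
\newblock Sur les d\'eformations isomonodromiques, I et II.
\newblock In {\em Math\'ematique et Physique}, Progr. Math. 37. Birkh\"auser, 1983.

\bibitem{Mi}
T.~Miwa.
\newblock Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions.
\newblock {\em Publ. RIMS}, \textbf{17}:703--721, 1981.

\bibitem{Pal}
J.~Palmer.
\newblock Zeros of the Jimbo, Miwa, Ueno tau function.
\newblock {\em J. Math. Phys.}, \textbf{40}:6638--6681, 1999.

\bibitem{PS}
M.~van der Put and M.F. Singer.
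\newblock {\em Galois Theory of Linear Differential Equations}.
\newblock Grundlehren 328, Springer, 2003.

\bibitem{SW}
G.~Segal and G.~Wilson.
\newblock Loop groups and equations of KdV type.
\newblock {\em Publ. Math. IH\'ES}, \textbf{61}:5--65, 1985.

\bibitem{Sib}
Y.~Sibuya.
\newblock {\em Linear Differential Equations in the Complex Domain: Problems of Analytic Continuation}.
\newblock Transl. Math. Monographs 82, AMS, 1990.

\end{thebibliography}

\end{document}
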